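\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\op}{\mathrm{op}}
\newcommand{\db}{\bar\partial}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}

\title[Localization length of quantum graphs]{The localization length
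of two-dimensional quantum graphs with random vertex conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We bound the localization length $\xi$ of a two-dimensional quantum
graph with independent Cauchy distributed $\delta$-type vertex
conditions in terms of its Drude conductance $\sigma$. The bound,
$\log\xi\lesssim\sigma^{1+\eps}$ for every $\eps>0$, has the exponent
predicted by the scaling theory of localization. On the square lattice
with weak disorder $\gamma$ it gives $\log\xi\le C\gamma^{-1-\eps}$.
Applications to films and to wedges near the threshold of recurrence
are discussed.
\end{abstract}

\maketitle

\section{Introduction}

Quantum graphs are among the simplest systems in which the effect of
disorder on waves can be studied; see \cite{BKbook} for an
introduction. The dependence of their spectra on the vertex conditions
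was analysed by Berkolaiko and Kuchment \cite{BK}. They showed that,
as the $\delta$-type condition at one vertex runs over its natural
parameter circle, the moving eigenvalues trace out a single analytic
spiral. Here we choose the point of this circle at random at every
vertex of a two-dimensional graph, and ask on what length scale the
eigenfunctions live.

The scaling theory of localization \cite{AALR,GLK,LR} gives a definite
answer. In a two-dimensional medium with time-reversal symmetry,
interference should lower the conductance by a constant whenever the
size of the sample doubles. The localization length $\xi$ should
therefore be exponential in the classical (Drude) conductance
$\sigma$, that is, $\log\xi\asymp\sigma$. The classical proofs of
localization \cite{FS,AM}, and their versions for quantum graphs over
$\Z^d$ \cite{EHS,KP1,KP2}, need strong disorder or energies near a
spectral edge, and do not reach this regime. Recently the Anderson
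model on $\Z^2$ with uniform potential was shown to have pure point
spectrum at every disorder \cite{OAI}. That work makes no claim about
exponential decay of eigenfunctions or dynamical localization, and
does not estimate $\xi$. Lower bounds on $\xi$ can be found in
\cite{SSW,BDH} and, for random band matrices, in \cite{LY}.

We prove the upper half of the predicted law, up to an arbitrarily
small loss in the exponent, for Cauchy distributed couplings. The
bound is
\[
 \log\xi\le C_\eps\,\sigma^{1+\eps}+8\log K .
\]
The constant $C_\eps$ depends only on $\eps$. Apart from $\sigma$, the
graph enters only through a crude bound $K$ on its local parameters.
We do not prove a matching lower bound, and the argument makes
essential use of the Cauchy law.

The results are stated in Section~\ref{sec:setup}. In
Section~\ref{sec:scattering} we attach a lead to every vertex and
follow the scattering matrix $S$ as the leads are closed. The link
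between Cauchy disorder and absorption goes back to Lloyd \cite{Ll},
and the leads are B\"uttiker's voltage probes \cite{Bu}. The Dirichlet
energy of the network with weights $|S_{xy}|^2$, and the fact that a
Cauchy closure does not increase it on average, appear in \cite{OAI}.

Section~\ref{sec:weak} contains the main step, a lower bound on the
amount by which this energy decreases. If a cell contains $n$ leads, a
fraction $n^{-1-\eps}$ of the energy is lost per unit time; the
expected value is $n^{-1}$. The proof combines a chain of differential
inequalities, in the spirit of Norris's lemma \cite{No}, with a Schur
multiplier and an entropy increment argument of the kind used for
random walks on groups \cite{KV}. In Section~\ref{sec:annulus} the
leads are thinned so that $n$ stays of order $\sigma$ at every scale.
Section~\ref{sec:decay} converts small conductance into exponential
decay by a finite-volume criterion modelled on \cite{ASFH,AENSS} and
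by spectral averaging \cite{SW,AW}. Section~\ref{sec:applications}
gives applications. One of them shows that localization at every
disorder persists on wedges in $\Z^3$ for all exponents below the one
at which the random walk ceases to be recurrent.

\section{Quantum graph Hamiltonian}
\label{sec:setup}

\subsection{Vertex conditions}

Let $\Gamma$ be a countable metric graph in which every vertex is
assigned a position in $\R^2$. We use the same letter for a vertex and
its position. Vertices may share a position and edges may cross. We
assume that the degrees, the number of vertices in a unit square, and
the planar distance between the ends of an edge are bounded, and that
the edge lengths $L_e$ lie in a compact subset of $(0,\infty)$.

The Hamiltonian $\cH$ acts as $-d^2/dx^2$ on the functions in
$\bigoplus_eH^2(e)$ that are continuous on $\Gamma$ and satisfy
\begin{equation}\label{eq:delta}
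 \sum_{e\ni v}\frac{df}{dx_e}(v)=\alpha_vf(v),\qquad
 \alpha_v=\alpha^0_v+\gamma\,\omega_v .
\end{equation}
Here the $\alpha_v^0$ are arbitrary real numbers, $\gamma>0$ is the
strength of the disorder, and the $\omega_v$ are independent
\emph{standard Cauchy} variables, with density $1/(\pi(1+t^2))$. In
the parametrization $\alpha=\rmi(z-1)/(z+1)$ of \cite{BK}, a standard
Cauchy $\alpha$ is a uniformly distributed point $z$ of the unit
circle.

The operator $\cH$ is self-adjoint and its compactly supported
functions form a core. Indeed, a function in the domain of the adjoint
of the compactly supported restriction lies in $\bigoplus_eH^2(e)$ and
satisfies the vertex conditions. It is approximated in the graph norm
by multiplying it by cutoffs that are constant near each vertex.

\subsection{Reduction to the vertices}

Let $\Sigma_D$ be the closure of the set of the Dirichlet eigenvalues
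$(\pi n/L_e)^2$, $n\ge1$, of the edges. For real $E\notin\Sigma_D$, a
continuous function solving $-f''=Ef$ on the edges is determined by
its vertex values, and
$-\sum_{e\ni v}f_e'(v)=\sum_uD_{vu}(E)f(u)$. An edge with ends $u,v$
contributes $\sqrt E\cot(\sqrt EL_e)$ to $D_{uu}$ and $D_{vv}$, and
$-\sqrt E/\sin(\sqrt EL_e)$ to $D_{uv}$ and $D_{vu}$.

Rectangles will have sides parallel to the axes and will be identified
with the sets of vertices they contain. Let $\cH_\Lambda$ be obtained
from $\cH$ by imposing the Dirichlet condition at all vertices outside
a rectangle $\Lambda$. Its Green function at the vertices of $\Lambda$
is
\begin{equation}\label{eq:green}
 \gamma^{-1}\bigl(H_\Lambda+\omega\bigr)^{-1},\qquad
 H=H(E)=\gamma^{-1}\bigl(D(E)+\alpha^0\bigr),
\end{equation}
where $H_\Lambda$ is the restriction of $H$ to $\Lambda$, and
functions of a vertex are identified with diagonal matrices.

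\begin{definition}
Let $K\ge2$. A real symmetric matrix $H$, indexed by sites with
positions in $\R^2$, is \emph{$K$-local} if each unit square contains
at most $K$ sites, $H_{xy}=0$ for $|x-y|>K$, and
$\sum_{y\ne x}|H_{xy}|\le K$ for all $x$. We put
\begin{gather*}
 \ell=\sup_x\sum_y|H_{xy}|\,|x-y|,\qquad
 \nu=\sup_Q\frac1{\operatorname{area}Q}\sum_{x\in Q}
       \im(H-\rmi)^{-1}_{xx},\\
 \sigma=1+\ell^2\nu ,
\end{gather*}
where $Q$ runs over the squares of side at least $K$. We call $\sigma$
the \emph{Drude conductance} of $H$.
\end{definition}

For the matrix in \eqref{eq:green}, $\ell$ is a bound on the velocity
times the lifetime $1/\gamma$, and $\nu$ is proportional to $\gamma$
times the density of states. So $\ell^2\nu$ is the usual product of
the density of states and the diffusion constant. One always has
$\ell\le K^2$ and $\nu\le4K$.

\subsection{Main results}

\begin{theorem}\label{thm:matrix}
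For every $\eps>0$ there is $C_\eps$ with the following property. If
$H$ is $K$-local with Drude conductance at most $\sigma$, then for
every rectangle $\Lambda$ and all $x,y\in\Lambda$
\begin{equation}\label{eq:xi}
 \E\bigl|(H_\Lambda+\omega)^{-1}_{xy}\bigr|^{1/2}\le Ce^{-|x-y|/\xi},
 \qquad \xi=K^8\exp\bigl(C_\eps\sigma^{1+\eps}\bigr),
\end{equation}
where $C$ is an absolute constant.
\end{theorem}

\begin{theorem}\label{thm:graph}
Let $J$ be a bounded open interval whose closure is disjoint from
$\Sigma_D$. Choose $K$ and $\sigma$ so that $H(E)$ is $K$-local with
Drude conductance at most $\sigma$ for all $E\in J$, and let $\xi$ be
as in \eqref{eq:xi}. Then for all edges $e,e'$
\begin{equation}\label{eq:dyn}
 \E\sup_{g}\bigl\|\one_e\,g(\cH)\,\one_{e'}\bigr\|_{\op}
 \le C(\Gamma,J,\gamma)\,e^{-\dist(e,e')/\xi}.
\end{equation}
Here $g$ runs over the Borel functions with $|g|\le\one_J$, and the
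distance is the planar distance between endpoints. Almost surely, the
spectral subspace of $J$ has an orthonormal basis of eigenfunctions
that decay at least as fast as $e^{-|x|/(2\xi)}$.
\end{theorem}

Finite $K$ and $\sigma$ exist for every such $J$ and every $\gamma>0$.
In particular, the whole spectrum is pure point if $\Sigma_D$ is
countable, as it is for a periodic graph.

Below, $C$ and $c$ without arguments in estimates denote absolute
constants, and $\|\cdot\|$ is the Hilbert--Schmidt norm. Since
$\omega$ is symmetric, we may replace it by $-\omega$ in the proof of
Theorem~\ref{thm:matrix}.

\section{Dependence of the scattering matrix on a vertex condition}
\label{sec:scattering}

\subsection{Leads}

Fix a $K$-local $H$ and a rectangle $\Lambda$. A \emph{state} is a
family $\zeta=(\zeta_x)_{x\in\Lambda}$ with $\im\zeta_x\ge0$. The lead
at $x$ is \emph{open} if $\im\zeta_x>0$, and \emph{closed} otherwise.
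Put
\[
 G=(H_\Lambda-\zeta)^{-1},\qquad
 S=1+2\rmi(\im\zeta)^{1/2}G(\im\zeta)^{1/2},\qquad P_{xy}=|S_{xy}|^2 .
\]
The values at closed leads will always be part of a sample $\omega$.
Then $G$ exists almost surely, because a null vector must vanish at
the open leads, and all principal submatrices of $H_\Lambda-\omega$
are almost surely invertible.

The matrix $S$ is symmetric. It is unitary because
$G-G^*=2\rmi G^*(\im\zeta)G$. Thus $P$ is symmetric and stochastic. We
write $c_x=1-P_{xx}$, which vanishes at closed leads.

\begin{lemma}\label{lem:one}
Replace the value $\zeta_w$ at an open lead by $\zeta'$, and put
$s=S_{ww}$ and $z=(\zeta'-\zeta_w)/(\zeta'-\overline{\zeta_w})$. The
new scattering matrix is $US(z)U$, where $U$ is a diagonal unitary
matrix and, for $x,y\ne w$,
\begin{gather*}
 S(z)_{xy}=S_{xy}+\frac{zS_{xw}S_{wy}}{1-zs},\\
 S(z)_{xw}=\frac{\sqrt{1-|z|^2}}{1-zs}\,S_{xw},\qquad
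 S(z)_{ww}=\frac{s-\bar z}{1-zs}.
\end{gather*}
\end{lemma}

\begin{proof}
With $d=\zeta'-\zeta_w$, the new Green matrix is
$G+dG\one_wG/(1-dG_{ww})$. Substitute
\[
 \frac d{2\rmi\im\zeta_w}=\frac z{1-z},\qquad
 1-dG_{ww}=\frac{1-zs}{1-z},\qquad
 \frac{\im\zeta'}{\im\zeta_w}=\frac{1-|z|^2}{|1-z|^2},
\]
and take $U_{ww}=(1-z)/|1-z|$ and $U_{xx}=1$ for $x\neq w$.
\end{proof}

We write $\partial_w$ and $\db_w$ for the derivatives in $z$ and
$\bar z$ at $z=0$, and $\cL_w=\partial_w\db_w$. By the lemma,
\begin{equation}\label{eq:dS}
 \partial_wS=S\one_wS,\qquad \db_wS=-\one_w,\qquad
 \cL_wS=-\tfrac12(\one_wS+S\one_w).
\end{equation}
On functions of $S$ that are invariant under $S\mapsto USU$, the
operator $\cL_w$ is the hyperbolic Laplacian
$(\im\zeta_w)^2\Delta_{\zeta_w}$.

\subsection{Closing the leads}

An \emph{exploration} starts from the state $\zeta\equiv\rmi$ and
consists of finitely many steps. Each step may depend on the past and
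is of one of two types:
\begin{enumerate}
\item[(a)] one $\zeta_w$ moves as a planar Brownian motion until a
stopping time, no later than it hits $\R$;
\item[(b)] the $\zeta_w$ in a set $O$ of open leads move for at most
unit time as the diffusion with generator $\cL=\sum_{w\in O}\cL_w$.
\end{enumerate}
To \emph{close} a lead is to run (a) until $\R$ is hit. A bounded
function that is superharmonic in each moving variable is a
supermartingale. Products of bounded harmonic functions of the
separate variables are martingales. Hence, if all the leads of a fixed
set are eventually closed, their values are independent standard
Cauchy variables, whatever the exploration was.

\begin{lemma}\label{lem:kron}
Let $w$ be open, and put $p_y=P_{wy}/c_w$ for $y\ne w$, with $p=0$ if
$c_w=0$. As functions of $z$,
\begin{equation}\label{eq:harm}
 P_{wy}(z)=c_w(z)p_y,\qquad
 P_{xy}(z)+c_w(z)p_xp_y\ \text{ is harmonic}\quad(x,y\ne w).
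\end{equation}
Let $f(x,y)$ be symmetric and zero on the diagonal, and let
\[
 F=\sum_{x,y}P_{xy}f(x,y),\qquad
 \delta_wf=\sum_{x,y\ne w}p_xp_yf(x,y)-2\sum_{y\ne w}p_yf(w,y).
\]
Then $\cL_wF=c_w^2\,\delta_wf$. If primes denote values after a step
of type {\rm(a)} at $w$, then $\E c_w'\le c_w$ and
\begin{equation}\label{eq:kron}
 \E F'-F=(c_w-\E c_w')\,\delta_wf .
\end{equation}
\end{lemma}

\begin{proof}
Lemma~\ref{lem:one} gives the first formula in \eqref{eq:harm}, with
$c_w(z)=c_w(1-|z|^2)/|1-zs|^2$. It also shows that $P_{xy}(z)$ is a
harmonic function plus $c_w^2p_xp_y|z|^2/|1-zs|^2$. Since
$c_w=1-|s|^2$,
\[
 \frac{c_w^2|z|^2}{|1-zs|^2}+c_w(z)=c_w\re\frac{1+zs}{1-zs},
\]
which is harmonic. Hence $F(z)+c_w(z)\delta_wf$ is harmonic. It
remains to note that $\cL_wc_w=-c_w^2$ in every state.
\end{proof}

For a function $U$ on $\Lambda$, possibly vector valued, define the
\emph{energy} and the \emph{drift}
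\[
 \cE(U)=\sum_{x,y}P_{xy}|U_x-U_y|^2,\qquad
 b_w(U)=\sum_yP_{wy}(U_y-U_w).
\]
For scalar $U$ we have $\cE(U)=\|[U,S]\|^2$. For
$f=|U_x-U_y|^2$ one finds
\begin{equation}\label{eq:ohm}
 \delta_wf=-2\Bigl|\sum_yp_y(U_y-U_w)\Bigr|^2,\qquad
 \cL_w\cE(U)=-2|b_w(U)|^2 .
\end{equation}
So every energy is a supermartingale. It is also unlikely to rise much
above its initial value.

\begin{lemma}\label{lem:fluct}
Let $U$ be real with $|U|\le1$, let $X=\cE(U)$, and let $X_0$ be its
initial value. At any stage of an exploration,
$\E(X-X_0)_+^2\le64X_0$.
\end{lemma}

\begin{proof}
Put $u_x=(U_x-U_w)S_{xw}$. By \eqref{eq:dS} and unitarity,
\[
 \partial_wX=\sum_{x,y}(U_x-U_y)^2\,\overline{S_{xy}}S_{xw}S_{wy}
 =-2\sum_{x,y}u_x\overline{S_{xy}}u_y .
\]
Hence $|\partial_wX|\le2\|u\|^2=2\bigl(b_w(U^2)-2U_wb_w(U)\bigr)$.
Since $\cL_wX\le0$,
\[
 \cL_w(X-X_0)_+^2\le2|\partial_wX|^2\le16\,b_w(U^2)^2+64\,b_w(U)^2 .
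\]
By \eqref{eq:ohm}, the function $(X-X_0)_+^2+8\cE(U^2)+32\cE(U)$ is
superharmonic in each variable. Its initial value is at most $64X_0$,
because $\cE(U^2)\le4\cE(U)$.
\end{proof}

\subsection{The initial state}

\begin{lemma}\label{lem:initial}
Let $\zeta\equiv\rmi$. If $U$ is real, $1$-Lipschitz, and vanishes on
$\Lambda$ outside a square of side $\rho\ge K^8$, then
$\cE(U)\le C\sigma\rho^2$. Moreover,
$\sum_{x,y}P_{xy}|x-y|^4\le CK^8\,\#\Lambda$.
\end{lemma}

\begin{proof}
We have $\|G\|_\op\le1$, $[U,G]=G[H_\Lambda,U]G$ and
$\|[H_\Lambda,U]\|_\op\le\ell$. Let $Q$ be the intersection of
$\Lambda$ with the tripled square. The commutator is supported in
$Q\times Q$, so $\cE(U)\le4\ell^2\|\one_QG\|^2=4\ell^2\|G\one_Q\|^2$.

With $G_\infty=(H-\rmi)^{-1}$,
\[
 \one_QG_\infty-G\one_Q=G\,(H_\Lambda\one_Q-\one_QH)\,G_\infty .
\]
The middle factor has entries only across the boundary of $Q$, and its
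squared norm is at most $CK^4\rho$. Also
$\|\one_QG_\infty\|^2=\sum_{x\in Q}\im(G_\infty)_{xx}\le9\nu\rho^2$.
Thus $\cE(U)\le C\ell^2\nu\rho^2+CK^8\rho\le C\sigma\rho^2$.

If $V$ is a coordinate function, then
$\|[V,[V,G]]\|_\op\le2\ell^2+K\ell\le3K^4$. This gives the second
claim.
\end{proof}

\section{A weak localization inequality}
\label{sec:weak}

Let $V$ be a real function on $\Lambda$, and put
\[
 Y=[V,S],\qquad M=S^*Y=S^*VS-V .
\]
The matrix $M$ is Hermitian, $\|M\|^2=\cE(V)$, and $M_{xx}=b_x(V)$.
By \eqref{eq:ohm}, the energy is dissipated through the diagonal of
$M$. We have to show that this diagonal carries nearly its fair share
of $\|M\|^2$.

For a set $O$ of leads let $P_O$ be the restriction of $P$ to $O$, and
define
\[
 g_k(O)=\sum_{a,b\in O}|M_{ab}|^2\,(P_O^k)_{ab},\qquad k\ge0 .
\]
These quantities are invariant under $S\mapsto USU$.

\begin{lemma}\label{lem:chain}
Starting from any state, perform a step of type {\rm(b)} with the set
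$O$ during the time $0\le t\le1$. Then, with $C_k$ depending only on
$k$,
\[
 \int_0^{1/2}\E g_k(O)\,dt\le
 C_k\bigl(\cE(V)|_{t=0}-\E\,\cE(V)|_{t=1}\bigr).
\]
\end{lemma}

\begin{proof}
All indices run over $O$. From \eqref{eq:dS},
\[
 \partial_yM=M\one_yS,\qquad \db_yM=S^*\one_yM,
\]
and on $O\times O$ we have $\cL S=-S$ and $\cL M=-M+S^*bS$, where $b$
is the diagonal part of $M$ restricted to $O$. Write $g_k=\|T\|^2$,
where
\[
 T(x_0,\dots,x_k)=M_{x_0x_k}\,S_1\cdots S_k,\qquad S_i=S_{x_{i-1}x_i}.
\]

Consider $\db_yT$ as a function of $(y,x_0,\dots,x_k)$. The derivative
of the first factor contributes
$\overline{S_{yx_0}}M_{yx_k}S_1\cdots S_k$, whose squared norm is
$g_{k+1}$. The derivative of $S_i$ forces $x_{i-1}=x_i=y$ and
contributes a term with squared norm $g_{k-1}$. Therefore
$\sum_y\|\db_yT\|^2\ge\frac12g_{k+1}-k^2g_{k-1}$.

By the product rule, $\cL T$ is the sum of $-(k+1)T$ and of terms of
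four kinds.
\begin{enumerate}
\item The term $(S^*bS)_{x_0x_k}S_1\cdots S_k$. Its squared norm is at
most $\|b\|^2=g_0$.
\item Terms containing $\sum_y\partial_yM\,\db_yS_i$. Here
$x_{i-1}=x_i=y$, and the first factor is $M_{x_0y}S_{yx_k}$. Summing
first over $x_{i+1},\dots,x_k$ bounds the squared norm by $g_{i-1}$.
\item Terms containing $\sum_y\db_yM\,\partial_yS_i$. By the
Cauchy--Schwarz inequality,
\[
 \Bigl|\sum_yS_{x_{i-1}y}\overline{S_{yx_0}}M_{yx_k}S_{yx_i}\Bigr|^2
 \le\sum_yP_{yx_0}|M_{yx_k}|^2P_{yx_i}.
\]
Summing first over $x_{i-1},\dots,x_0$ bounds the squared norm by
$g_{k-i+1}$.
\item Terms containing $\sum_y\partial_yS_i\,\db_yS_j$ with $i\ne j$.
Here $y=x_{j-1}=x_j$ is also inserted between $x_{i-1}$ and $x_i$. The
path then contains a loop based at $y$, of total weight at most $1$.
Erasing the loop bounds the squared norm by $g_{k-|i-j|}$.
\end{enumerate}
It follows that
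\[
 \cL g_k\ge\sum_y\|\db_yT\|^2-2\|T\|\,\|\cL T\|
 \ge\tfrac12g_{k+1}-C_k\sum_{i\le k}g_i .
\]
Take expectations, multiply by $(1-t)^{k+1}$, and integrate by parts.
Induction on $k$ gives
$\int_0^1(1-t)^k\,\E g_k\,dt\le C_k\int_0^1\E g_0\,dt$. By
\eqref{eq:ohm}, the last integral is half the decrease of
$\E\,\cE(V)$.
\end{proof}

The next lemma is deterministic. For $\rho>0$ put
\[
 \widetilde Y_{xy}=\rho\sin\bigl((V_x-V_y)/\rho\bigr)S_{xy}.
\]
This matrix is $\rho/(2\rmi)$ times the difference of two unitary
conjugates of $S$. So $\|\widetilde Y\|_\op\le\rho$, and clearly
$|\widetilde Y_{xy}|\le\rho|S_{xy}|$.

\begin{lemma}\label{lem:collision}
Let $F$ be a set of at most $n$ leads, and let
$\lambda(F)=\sum_{x\in F,\,y\notin F}P_{xy}$. For every $0<\eta<1$ and
every integer $k\ge1$,
\begin{multline*}
 \|Y\one_F\|^2\le6\|(Y-\widetilde Y)\one_F\|^2+12\rho^2\lambda(F)
 +10\eta\rho^2\,\#F\\
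 +C(\eta,k)\,n^{1+2/(\eta k)}\sum_{i\le2k}g_i(F).
\end{multline*}
\end{lemma}

\begin{proof}
Let $\widehat P$ be the symmetric stochastic matrix on $F$ obtained by
increasing the diagonal of $P_F$. Define $\mu$ by
$\log\mu=(2/\eta)(1+k^{-1}\log n)$.

\emph{Choice of the number of steps.} Let $(X_j)$ be the Markov chain
$\widehat P$ started at $y\in F$. Let $h_j(y)$ be the entropy of
$X_j$, and put
\[
 t_j=\widehat P^j(y,X_j)\big/\widehat P^{j+1}(y,X_{j+1}).
\]
Then $\E_y\log t_j=h_{j+1}(y)-h_j(y)$. Since the columns of
$\widehat P$ sum to one, $\E_yt_j^{-1}\le1$. Hence
$\E_y\log_+t_j\le h_{j+1}(y)-h_j(y)+1$. As $0\le h_j\le\log n$, there
is $j$ with $0\le j<k$ such that
\[
 \sum_{y\in F}\E_y\log_+t_j\le(1+k^{-1}\log n)\,\#F .
\]
Fix this $j$. From
$t/(\mu+t)\le\mu^{-1/2}+2\log_+t/\log\mu$ and $\mu^{-1/2}\le\eta$ we
get
\begin{equation}\label{eq:entropy}
 \sum_{y\in F}\E_y\frac{t_j}{\mu+t_j}\le2\eta\,\#F .
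\end{equation}

\emph{A decomposition.} For $y\in F$ let $u$, $v$, $w$ be the $y$-th
rows of $\widehat P^j$, $\widehat P^{j+1}$, $\widehat P^{j+2}$. We
extend them by zero outside $F$ and regard them as diagonal matrices.
Write $\widetilde Yu^{1/2}=Z_1+Z_2$, where
\[
 (Z_1)_{xa}=\frac{\mu v(x)}{\mu v(x)+u(a)}\,\widetilde Y_{xa}u(a)^{1/2}
\]
and $0/0=0$. For $\alpha,\beta>0$ the kernel
\[
 \frac{2\sqrt{\alpha\beta}}{\alpha+\beta}
 =\int_0^\infty\sqrt{2\alpha}\,e^{-\alpha t}\sqrt{2\beta}\,e^{-\beta t}\,dt
\]
is an inner product of unit vectors, so it is a Schur multiplier of
norm at most one. Therefore $Z_1=v^{1/2}Z$ with
$\|Z\|_\op\le\frac12\rho\sqrt\mu$.

Let $B_y=\{b\in F:w(b)<\eta/(\mu n)\}$. Then
\[
 \|\one_{B_y}S^*Z_1\|^2\le\tfrac14\rho^2\mu\,\|\one_{B_y}S^*v^{1/2}\|^2
 \le\tfrac14\rho^2\mu\sum_{b\in B_y}w(b)\le\tfrac14\eta\rho^2 .
\]
Summed over $y$, the matrices $u$ give $\one_F$. Thus the rows of
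$Z_2$ outside $F$ contribute at most $\rho^2\lambda(F)$ to
$\sum_y\|Z_2\|^2$. By \eqref{eq:entropy}, the rows inside $F$
contribute at most $2\eta\rho^2\#F$. With
$\widetilde M=S^*\widetilde Y$ we obtain
\begin{equation}\label{eq:badrows}
 \sum_y\|\one_{B_y}\widetilde Mu^{1/2}\|^2
 \le2\rho^2\lambda(F)+5\eta\rho^2\,\#F .
\end{equation}
Inserting $\one_F+\one_{F^c}$ between $S^*$ and $\widetilde Y$ gives
\begin{equation}\label{eq:outrows}
 \sum_y\|\one_{F^c}\widetilde Mu^{1/2}\|^2
 =\|\one_{F^c}\widetilde M\one_F\|^2\le4\rho^2\lambda(F).
\end{equation}

\emph{The remaining rows.} On $F\setminus B_y$ we have
$\mu nw/\eta\ge1$. Entrywise, $\widehat P\le P_F+1$. Hence
\[
 \sum_y\|\one_{F\setminus B_y}Mu^{1/2}\|^2
 \le\frac{\mu n}\eta\sum_{a,b\in F}|M_{ab}|^2(\widehat P^{2j+2})_{ab}
 \le\frac{4^k\mu n}\eta\sum_{i\le2k}g_i(F).
\]
Replacing $M$ by $\widetilde M$ on the left costs a factor $2$ and an
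additional term $2\|(Y-\widetilde Y)\one_F\|^2$. Adding
\eqref{eq:badrows} and \eqref{eq:outrows} then bounds
$\|\widetilde M\one_F\|^2=\|\widetilde Y\one_F\|^2$. The claim
follows, because
$\|Y\one_F\|^2\le2\|\widetilde Y\one_F\|^2+2\|(Y-\widetilde Y)\one_F\|^2$
and $\mu=e^{2/\eta}n^{2/(\eta k)}$.
\end{proof}

\section{Conductance of an annulus}
\label{sec:annulus}

For disjoint $A,A'\subset\Lambda$, let $t_\Lambda(A,A')$ be the
$A\times A'$ block of $S$ in the state with $\zeta=\rmi$ on
$A\cup A'$ and $\zeta=\omega$ elsewhere. Its squared norm is the
Landauer conductance between $A$ and $A'$. Let $Q_0\subset Q_1\subset
Q_2$ be concentric half-open squares with sides $N$, $3N$, $5N$, and
let $W=Q_2\setminus Q_1$. All sets are understood to be intersected
with $\Lambda$.

\begin{proposition}\label{prop:annulus}
For all $\eps,\delta_0>0$ there is $C(\eps,\delta_0)$ such that
\[
 \E\|t_\Lambda(Q_0,W)\|^2\le\delta_0
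\]
for every rectangle $\Lambda\subset Q_2$ and every
$N\ge K^8\exp\bigl(C(\eps,\delta_0)\sigma^{1+\eps}\bigr)$.
\end{proposition}

In this section only the leads in $I=Q_1\setminus Q_0$ move. We put
$B=\Lambda\setminus I$ and denote by $O$ the set of open leads in $I$.
Let
\[
 a_x=\sum_yP_{xy}|x-y|^2,\qquad \cE=\sum_xa_x,\qquad
 \cA=\sum_{(x,y)\notin B\times B}P_{xy}|x-y|^2 .
\]
Thus $\cE$ is the energy of the position function, and
$\sum_{x\in I}a_x\le\cA\le2\sum_{x\in I}a_x$. By Lemma~\ref{lem:kron},
$\cE-\cA$ is a submartingale. So the mean of $\cA$ decreases at least
as much as that of $\cE$.

To measure the energy in jumps longer than $\rho$, put
\[
 \psi_\rho(\Delta)=\sum_{i=1,2}
 \bigl(\Delta_i^2-\rho^2|e^{\rmi\Delta_i/\rho}-1|^2\bigr),\qquad
 \cT_\rho=\sum_{x,y}P_{xy}\psi_\rho(x-y).
\]
The function $\psi_\rho(\Delta)$ is comparable to
$\min(|\Delta|^4/\rho^2,|\Delta|^2)$. Consequently there is an
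absolute constant $q\ge1$ with
\begin{equation}\label{eq:quasi}
 \psi_\rho(\Delta+\Delta')\le
 q\bigl(\psi_\rho(\Delta)+\psi_\rho(\Delta')\bigr).
\end{equation}

\subsection{Thinning the leads}

\begin{lemma}\label{lem:thin}
Let $R>0$. From any state there is a sequence of steps of type
{\rm(a)} after which
\[
 \E\,\#O'\le2q\,\cA/R^2,\qquad
 \E\cT_\rho'\le4\cT_\rho+16\,\cA R/\rho\quad\text{for all }\rho\ge R .
\]
Here primes denote the final values and the other quantities refer to
the starting state.
\end{lemma}

\begin{proof}
\emph{Step 1: closing the leads with short jumps.} Put
$\varphi_x=a_x/c_x$, with $\varphi_x=0$ if $c_x=0$. As long as some
$w\in O$ has $\varphi_w<R^2$, close one with the smallest $\varphi_w$.
At the end
\begin{equation}\label{eq:mass}
 R^2\sum_{x\in I}c_x\le\sum_{x\in I}a_x .
\end{equation}

Closing a lead with $c_w=0$ does not change $P$, so consider a closure
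with $c_w>0$. Write $\varphi=\varphi_w$ and $\beta=\sum_yp_y(y-w)$. By
\eqref{eq:kron} and \eqref{eq:ohm}, the mean of $\cE$ decreases by
$2c_w|\beta|^2$. Let $d$ be the total mean decrease of $\cE$ in
Step~1, so that
\begin{equation}\label{eq:d}
 d=2\,\E\sum c_w|\beta|^2\le\cA ,
\end{equation}
where the sum is over the closures.

We claim that
\begin{equation}\label{eq:flux}
 \E\sum c_w\varphi^2\le3R^2\cA .
\end{equation}
To prove it, consider
\[
 \Theta=\sum_{x\in I}\ \max_{0\le\kappa\le2R^2}
 \Bigl(\kappa a_x-\frac{\kappa^2c_x}4\Bigr)+2R^2\sum_{x\in B}a_x .
\]
The maximum is attained at $\kappa_x=2\min(\varphi_x,R^2)$. Put
$\kappa_x=2R^2$ for $x\in B$. By the choice of $w$, we have
$\kappa_x\ge2\varphi$ whenever $p_x>0$.

The closure removes the term of $w$, which equals $c_w\varphi^2$. For
$x\ne w$, \eqref{eq:harm} shows that the mean of $c_x$ does not
increase and that the mean of $a_x$ increases by
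$c_wp_x(\varphi+2(w-x)\cdot\beta)$. Using the old $\kappa_x$ in the
new maxima, we see that the mean increment of $\Theta$ is at least
\[
 -c_w\varphi^2+c_w\sum_xp_x\kappa_x\bigl(\varphi+2(w-x)\cdot\beta\bigr).
\]
Split $\kappa_x=2\varphi+(\kappa_x-2\varphi)$. The first part
contributes $2c_w\varphi(\varphi-2|\beta|^2)$. The second contributes
at least $-2R^2c_w|\beta|^2$, because
\[
 \varphi+2(w-x)\cdot\beta\ge-|x-w|^2|\beta|^2/\varphi,\qquad
 \sum_xp_x|x-w|^2=\varphi .
\]
(If $\varphi=0$, then $\beta=0$ and both parts vanish.) So the mean
increment is at least $c_w\varphi^2-6R^2c_w|\beta|^2$.

On the other hand, $2R^2(\cE-\cA)\le\Theta\le2R^2\cE$ in every state.
The total mean increment of $\Theta$ is therefore at most
$2R^2(\cA-d)$. Together with \eqref{eq:d} this gives \eqref{eq:flux}.

Now $\cT_\rho=\cE-\cE(U)$ with
$U=\rho\,(e^{\rmi x_1/\rho},e^{\rmi x_2/\rho})$, and
\[
 \Bigl|\sum_yp_y(U_y-U_w)\Bigr|\le|\beta|+\frac\varphi{2\rho}.
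\]
By \eqref{eq:kron} and \eqref{eq:ohm}, a closure increases the mean of
$\cT_\rho$ by at most $2c_w|\beta|\varphi/\rho+c_w\varphi^2/(2\rho^2)$.
By \eqref{eq:d}, \eqref{eq:flux} and the Cauchy--Schwarz inequality,
the total increase in Step~1 is at most $4\cA R/\rho$.

\emph{Step 2: removing the weakly coupled leads.} Put
$\kappa=1/(2q)$. Visit each remaining lead $w\in O$ once. If
$c_w\ge\kappa$, do nothing. Otherwise move $\zeta_w$ until
$c_w=\kappa$ or the lead closes.

In either case the lead stays open with probability at most
$c_w/\kappa$. Since $c_w=\frac12\cE(\one_w)$ is a supermartingale
before the visit, \eqref{eq:mass} gives the bound on $\E\#O'$.

The function $-\log(1-c_w(z))=-2\log|S(z)_{ww}|$ is harmonic where
$c_w(z)<1$. So in the second case the lead stays open with probability
$\log(1-c_w)/\log(1-\kappa)\ge(1-\kappa)c_w/\kappa$. In both cases,
therefore, $c_w-\E c_w'\le\kappa c_w$.

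Give the weight $m_x=2$ to the leads not yet visited and the weight
$m_x=1$ to all others, and consider
$F=\sum P_{xy}m_xm_y\psi_\rho(x-y)$. At the visit to $w$ put
$\Psi=\sum_yp_ym_y\psi_\rho(y-w)$. Lowering $m_w$ to $1$ decreases $F$
by $2c_w\Psi$. By \eqref{eq:kron} and \eqref{eq:quasi}, the motion of
$\zeta_w$ then increases its mean by at most
$\kappa c_w\cdot4q\Psi=2c_w\Psi$. So $F$ is a supermartingale. It
starts below $4\cT_\rho$ and ends equal to $\cT_\rho$. Thus Step~2
multiplies the mean of $\cT_\rho$ by at most $4$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:annulus}}

The exploration proceeds in rounds $j=0,1,\dots$. In round $j$ we
apply Lemma~\ref{lem:thin} with
\[
 R_j=K^8(16e^{2q})^j,
\]
and then perform a step of type (b) with the set $O$ for unit time.

Let $s_j=C_0\sigma(1-\theta)^j$, where $C_0$ is a large absolute
constant and $\theta\in(0,\frac12]$ will be chosen below. Fix a small
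$s_*\in(0,1)$, and let $j_*$ be the first $j$ with $s_j\le s_*$. We
show by induction that for $j\le j_*$, at the start of round $j$,
\begin{equation}\label{eq:induction}
 \E\cA\le s_jN^2,\qquad
 \E\cT_\rho\le4s_jN^2R_j/\rho\quad\text{for all }\rho\ge R_j .
\end{equation}
For $j=0$ this follows from Lemma~\ref{lem:initial}, since
$\#\Lambda\le CKN^2$.

Assume \eqref{eq:induction} for some $j<j_*$, and write $s=s_j$ and
$R=R_j$. Lemma~\ref{lem:kron} and \eqref{eq:quasi} give
$\cL\cT_\rho\le2q\cT_\rho$. Hence, at all times $0\le t\le1$ of the
step of type (b),
\begin{equation}\label{eq:during}
 \E\cA\le sN^2,\qquad \E\#O\le\frac{2qsN^2}{R^2},\qquad
 \E\cT_\rho\le\frac{32e^{2q}sN^2R}\rho .
\end{equation}
The last bound implies the second half of \eqref{eq:induction} for
$j+1$.

To prove the first half, take large constants $A_1,A_2,A_3$ and a
small constant $\eta$, and put
\[
 \rho=A_1R,\qquad r=A_2\rho,\qquad n=A_3\sigma .
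\]
Assume that $N\ge A_3\sigma r$. Cover the plane by a grid of squares
of side $r$, with a uniformly random shift independent of the
exploration. Call a square \emph{bad} if it contains more than $n$
leads of $O$, or if it contains sites of both $I$ and $B$. We estimate
$\E\sum_{x\in I}a_x$ at time $t$ separately over the bad and the other
squares.

\emph{Bad squares.} For a square $Q$ of the grid choose two functions
$U^1,U^2$ with $|U^i|\le1$ and Lipschitz constant $C/r$. We require
that $U^i$ vanishes outside the fivefold square and equals the
centered $i$-th coordinate divided by $3r$ on the tripled square. Put
$X_Q=\cE(U^1)+\cE(U^2)$. The jumps of length at most $r$ contribute at
most $9r^2X_Q$ to $\sum_{x\in Q}a_x$. All longer jumps together
contribute at most $C\cT_\rho$. By Lemmas~\ref{lem:initial}
and~\ref{lem:fluct},
\[
 \E(X_Q-C\sigma)_+^2\le C\sigma .
\]
At most $CN^2/r^2$ squares meet $\Lambda$, and at most $CN/r$ of them
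meet both $I$ and $B$. By \eqref{eq:during},
\[
 \delta:=\frac{\sigma r^2}{N^2}\,\E\#\{\text{bad squares}\}
 \le\frac{C(A_1A_2)^2s}{A_3}+\frac C{A_3}.
\]
By the Cauchy--Schwarz inequality, the bad squares contribute at most
\begin{equation}\label{eq:badsq}
 CN^2(\delta+\sqrt\delta)+C\,\E\cT_\rho .
\end{equation}

\emph{The other squares.} Apply Lemma~\ref{lem:collision} to
$F=O\cap Q$ and to the two coordinate functions $V$, and sum. We have
$\|Y-\widetilde Y\|^2\le C\cT_\rho$ and $\sum_Fg_i(F)\le g_i(O)$. From
now on $g_i$ denotes $g_i(O)$ summed over the two coordinates.

Only jumps that leave $Q$ contribute to $\lambda(F)$. Two points $x,y$
are separated by the grid with probability at most $2|x-y|/r$. So
\[
 \rho^2\,\E\sum_F\lambda(F)
 \le\frac{2\rho^2}r\,\E\sum_{x\in O}\sqrt{a_x}
 \le\frac{2\rho^2}r\,(\E\#O\cdot\E\cA)^{1/2}
 \le\frac{CA_1sN^2}{A_2}.
\]
Adding \eqref{eq:badsq} and using \eqref{eq:during}, we obtain
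\begin{multline*}
 \E\cA\le CN^2\Bigl(\frac s{A_1}+\frac{A_1s}{A_2}+\eta A_1^2s
 +\delta+\sqrt\delta\Bigr)\\
 +C(\eta,k)\,n^{1+2/(\eta k)}\sum_{i\le2k}\E g_i .
\end{multline*}
Recall that $s>s_*$. Choose first $A_1$, then $A_2$ and $\eta$, and
then $A_3$, all depending only on $s_*$, so that the first term is at
most $sN^2/4$. Then choose $k$ with $2/(\eta k)\le\eps/2$.

Average over $0\le t\le\frac12$ and apply Lemma~\ref{lem:chain}. Since
$\E\cA$ decreases in time, and at least as fast as $\E\cE$, we get
\[
 \E\cA|_{t=1}\le\tfrac14sN^2+L\bigl(sN^2-\E\cA|_{t=1}\bigr),\qquad
 L=C(\eps,s_*)\,\sigma^{1+\eps/2}\ge1 .
\]
This is the first half of \eqref{eq:induction} for $j+1$, with
$\theta=3/(4(1+L))$.

The number of rounds is
$j_*\le1+\theta^{-1}\log(C_0\sigma/s_*)\le C(\eps,s_*)\sigma^{1+\eps}$.
Hence the requirement $N\ge A_1A_2A_3\sigma R_{j_*}$ holds under the
hypothesis of the proposition.

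Finally, let $U$ be $N^{-1}$-Lipschitz, equal to $1$ on $Q_0$ and to
$0$ on $W$. Pairs in $B\times B$ on which $U$ differs are at least $N$
apart. So at the start of round $j_*$, by \eqref{eq:induction},
\[
 \E\,\cE(U)\le N^{-2}\bigl(\E\cA+C\,\E\cT_N\bigr)\le Cs_* .
\]
Now close all the remaining leads in $I$. The mean of $\cE(U)$ does
not increase, and its final value is $2\|t_\Lambda(Q_0,W)\|^2$. It
remains to take $s_*$ to be a small multiple of $\delta_0$. \qed

\section{Exponential decay}
\label{sec:decay}

\subsection{Conductances in series}

Suppose that $\zeta=\rmi$ on a set $W$ and that the leads of $W$ are
then closed. The resolvent identity shows, as in Lemma~\ref{lem:one},
that the block of $S$ on the set $X$ of the other leads becomes
\begin{equation}\label{eq:block}
 S_{XX}+S_{XW}Z(1-S_{WW}Z)^{-1}S_{WX}.
\end{equation}
Here $Z$ is diagonal, with the independent uniform phases
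$(\omega_w-\rmi)/(\omega_w+\rmi)$ as entries.

For $y\in\Lambda\setminus A$ put
$\tau(A,y)=\E\|t_\Lambda(A,\{y\})\|^{1/2}$. By unitarity, $\tau\le1$.
For disjoint $A,A'$ not containing $y$,
\begin{equation}\label{eq:subadd}
 \tau(A,y)\le\tau(A\cup A',y)\le\tau(A,y)+\tau(A',y).
\end{equation}
The first inequality follows from Jensen's inequality, because
$\|t_\Lambda(A,\{y\})\|^2=c_y$ is a supermartingale. For the second,
split the column $t_\Lambda(A\cup A',\{y\})$ into its parts in $A$ and
$A'$. The part in $A$ is the value at $Z=0$ of the analytic function
\eqref{eq:block} with $W=A'$, and $\|\cdot\|^{1/2}$ is
plurisubharmonic. The part in $A'$ is treated in the same way.

\begin{lemma}\label{lem:series}
Let $Q_0$, $Q_2$ and $W$ be as in Section~\ref{sec:annulus}, with
$N\ge K^8$. For any rectangle $\Lambda$ and any
$y\in\Lambda\setminus Q_2$,
\[
 \tau(Q_0,y)\le C_1\,
 \E\|t_{\Lambda\cap Q_2}(Q_0,W)\|^{1/2}\;\tau(Q_2,y),
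\]
where $C_1$ is an absolute constant.
\end{lemma}

\begin{proof}
We use three Green matrices, each with $\zeta=\rmi$ at the open leads
and $\zeta=\omega$ at the others:
\begin{itemize}
\item $G$ acts in $\Lambda$, with open leads $Q_0\cup W\cup\{y\}$;
\item $G_1$ acts in $\Lambda\cap Q_2$, with open leads $Q_0\cup W$;
\item $G_2$ acts in $\Lambda$, with open leads $Q_2\cup\{y\}$.
\end{itemize}
By unitarity of $S$, we have $\|\one_WG\one_W\|_\op\le1$.

Let $\chi$ have values in $[0,1]$ and Lipschitz constant $1/(N-2K)$.
We take it equal to $1$ within distance $K$ of $Q_1$ and to $0$ within
distance $K$ of the complement of $Q_2$. Then $T=[H_\Lambda,\chi]$ is
supported in $W\times W$, and $\|T\|_\op\le\ell/(N-2K)\le1$. The
resolvent identity gives
\[
 \chi G=G_1\chi+G_1TG,\qquad G(1-\chi)=(1-\chi)G_2+GTG_2 .
\]
Put $t_1=\|\one_{Q_0}G_1\one_W\|$ and $t_2=\|\one_{Q_2}G_2\one_y\|$.
The two identities imply
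\[
 \|\one_{Q_0}G\one_W\|\le2t_1,\qquad \|\one_WG\one_y\|\le2t_2,\qquad
 \|\one_{Q_0}G\one_y\|\le2t_1t_2 .
\]
Now close $W$. By \eqref{eq:block} and Lemma~\ref{lem:kolm}, the mean
of $\|t_\Lambda(Q_0,\{y\})\|^{1/2}$ over $\omega|_W$ is at most
$C(t_1t_2)^{1/2}$. The factors $t_1$ and $t_2$ depend on $\omega$ in
$Q_1\setminus Q_0$ and outside $Q_2$ respectively, so they are
independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrix}]
Choose $\delta_0$ with $25C_1\delta_0^{1/4}=e^{-1}$, and take the
smallest $N$ allowed by Proposition~\ref{prop:annulus}. Tile the plane
by squares of side $N$. Let $Q_0$ be a tile with $y\notin Q_2$. By
Lemma~\ref{lem:series} and \eqref{eq:subadd}, $\tau(Q_0,y)$ is at most
$e^{-1}$ times the largest value of $\tau(\cdot,y)$ over the $25$
tiles that make up $Q_2$. Iterate this, starting from the tile
containing $x$, and use $\tau\le1$ and \eqref{eq:subadd}. We get
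\[
 \tau(\{x\},y)\le Ce^{-c|x-y|/N}\qquad(x\ne y).
\]
This bounds $\E|G_{xy}|^{1/2}$ when $x$ and $y$ are the only open
leads. For $x=y$ we have $|G_{xx}|\le1$ when $x$ is open. Closing the
lead at $x$ or at $y$ multiplies $G_{xy}$ by $(1-z)/(1-zs)$, with $z$
uniform on the circle and $|s|\le1$. The mean of $|1-zs|^{-1/2}$ is
bounded, and \eqref{eq:xi} follows after increasing $C_\eps$.
\end{proof}

\subsection{Eigenfunctions}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
The operator $\cH_\Lambda$ has finitely many eigenvalues $E$ in $J$.
Let $\Pi_E(u,v)$ be the kernels of their eigenprojections, and let
$G(u,v;E)$ be the Green function \eqref{eq:green}. Fix all couplings
except $\alpha_u$. By the rank-one formula,
\[
 G(u,u;E)=\frac1{\alpha_u-m(E)},\qquad G(v,u;E)=r(E)\,G(u,u;E),
\]
where $m$ and $r$ are meromorphic in $E$ and independent of
$\alpha_u$. The function $m$ increases between its poles. The
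eigenvalues with $\Pi_E(u,u)>0$ are the solutions of $m(E)=\alpha_u$,
and at these points
\[
 \Pi_E(u,u)=1/m'(E),\qquad \Pi_E(v,u)=r(E)/m'(E).
\]
The first of these is the formula $dE/d\alpha=|f(u)|^2$ of \cite{BK}.

Let $p$ be the density of $\alpha_u$, and let $\E_u$ be the mean over
$\alpha_u$. The substitution $\alpha_u=m(E)$ gives
\[
 \E_u\sum_{E\in J}\Pi_E(u,u)^{1/2}|\Pi_E(v,u)|^{1/2}
 =\int_Jp(m(E))\,|r(E)|^{1/2}\,dE .
\]
For the Cauchy density,
$p(m)\le C\gamma^{-1/2}\,\E_u|\alpha_u-m|^{-1/2}$ for all real $m$. So
the right side is at most
$C\gamma^{-1/2}\int_J\E_u|G(v,u;E)|^{1/2}dE$. The same holds with $u$
and $v$ exchanged. Since $|\Pi_E(u,v)|^2\le\Pi_E(u,u)\Pi_E(v,v)$, the
Cauchy--Schwarz inequality and Theorem~\ref{thm:matrix} yield
\[
 \E\sum_{E\in J}|\Pi_E(u,v)|\le C\gamma^{-1}|J|\,e^{-|u-v|/\xi}.
\]
On an edge, an eigenfunction with $E\in J$ is a uniformly bounded
linear function of its two endpoint values. This proves
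\eqref{eq:dyn} for $\cH_\Lambda$.

As $\Lambda$ increases to the plane, $\cH_\Lambda\to\cH$ in the strong
resolvent sense, because the operators eventually agree on each
function of the core. Fatou's lemma gives \eqref{eq:dyn} with the
supremum taken over continuous $g$ compactly supported in $J$. For
fixed vectors, this supremum is the total variation of a spectral
measure on $J$. So it does not change when Borel $g$ are admitted.

By \eqref{eq:dyn}, almost surely, for every $e'$,
\[
 \sum_ee^{\dist(e,e')/(2\xi)}\sup_g\|\one_eg(\cH)\one_{e'}\|_\op<\infty .
\]
Let $\phi$ be supported on $e'$. The trajectory
$e^{-\rmi t\cH}\one_J(\cH)\phi$ is bounded in the graph norm and
uniformly small outside a finite part of $\Gamma$. It is therefore
precompact, so $\one_J(\cH)\phi$ lies in the closed span of the
eigenfunctions. Taking $g=\one_{\{E\}}$ shows that each eigenspace is
the closed span of functions with the stated decay. The Gram--Schmidt
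process completes the proof.
\end{proof}

\section{Some applications}
\label{sec:applications}

In this section all edges have length one and $\alpha^0=0$. Then
$\Sigma_D=\{\pi^2n^2:n\ge1\}$ and
\[
 D(E)=\frac{\sqrt E}{\sin\sqrt E}\bigl(\cos\sqrt E\cdot\deg-A\bigr),
\]
where $A$ is the adjacency matrix. The interval $J$ is as in
Theorem~\ref{thm:graph}.

\subsection{The square lattice at weak disorder}

\begin{corollary}
On $\Z^2$, for $0<\gamma\le1$, the bound \eqref{eq:dyn} holds with
\[
 \log\xi\le C(\eps,J)\,\gamma^{-1-\eps}.
\]
For the discrete Lloyd model $A+\gamma\omega$, at every real energy,
the half moment of the Green function in a rectangle is at most
$C\gamma^{-1/2}e^{-|x-y|/\xi}$ with $\log\xi\le C(\eps)\gamma^{-1-\eps}$.
\end{corollary}

\begin{proof}
In both cases $K$ and $\ell$ are $O(1/\gamma)$. The density of states
of $A$ is bounded apart from one logarithmic singularity, so
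$\nu=O(\gamma\log(2/\gamma))$. Hence
$\sigma=O(\gamma^{-1}\log(2/\gamma))$. Apply Theorems~\ref{thm:graph}
and~\ref{thm:matrix} with $\eps/2$.
\end{proof}

The mean free path in these models is of order $1/\gamma$, so the
scaling theory predicts $\log\xi\asymp1/\gamma$ in the bulk of a band.

\subsection{Films and wedges}

We place a vertex $(x_1,x_2,x_3)\in\Z^3$ at the point $(x_1,x_2)$.

\begin{corollary}
On the film $\Z^2\times\{1,\dots,h\}$, the bound \eqref{eq:dyn} holds
with $\log\xi\le C(\eps,J,\gamma)\,h^{1+\eps}$.
\end{corollary}

\begin{proof}
Here $\ell=O(1)$, while $K$ and $\nu$ are $O(h)$.
\end{proof}

Consider finally the wedge in $\Z^3$ defined by
\[
 0\le x_3\le\log^a(2+|x_1|+|x_2|),\qquad a>0 .
\]
The simple random walk on it is recurrent if and only if $a\le1$
\cite{Ly}. The exponent in Theorem~\ref{thm:matrix} is just what is
needed to reach this threshold from below.

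\begin{corollary}
If $a<1$, then for every $\gamma>0$ the Hamiltonian on the wedge
almost surely has pure point spectrum. For each $\delta>0$, the
spectral subspace of $J$ has an orthonormal basis of eigenfunctions
that decay at least as fast as $\exp(-|x|^{1-\delta})$.
\end{corollary}

\begin{proof}
Fix $x$, and let $R=|x-y|$ be large. Stop the iteration in the proof
of Theorem~\ref{thm:matrix} after $\lfloor R/(10N)\rfloor$ steps. It
then uses Proposition~\ref{prop:annulus} only for rectangles within
distance $R$ of $x$. There we may replace $H$ by its restriction to
the sites within distance $2R$ of $x$, for which $K$ and $\sigma$ are
$O(\log^aR)$. Lemma~\ref{lem:series} uses only the bounds on $\ell$
and on the range of $H$, which hold on the whole wedge.

Choosing $\eps$ with $(1+\eps)a<1$ gives $N=R^{o(1)}$. Hence
$\E|G(x,y;E)|^{1/2}\le\exp(-R^{1-o(1)})$, uniformly in $\Lambda$ and
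$E\in J$. The proof of Theorem~\ref{thm:graph} now applies with this
rate of decay, since the degrees are bounded and the volume grows
polynomially. The set $\Sigma_D$ is countable and so carries no
continuous spectrum.
\end{proof}

\appendix
\section{A fractional moment bound}

We used the following consequence of Kolmogorov's classical inequality
for functions with positive real part. Stronger bounds of the same
dimension-free type are proved in \cite{AENSS,OAI}.

\begin{lemma}\label{lem:kolm}
Let $Z$ be a diagonal matrix of independent uniform phases, $T$ a
contraction, $F$ a matrix and $\phi$ a vector. Then
\[
 \E\|FZ(1-TZ)^{-1}\phi\|^{1/2}\le C\,\|F\|^{1/2}\|\phi\|^{1/2}.
\]
\end{lemma}

\begin{proof}
Suppose first that $F$ has one row, and normalize $\|F\|=\|\phi\|=1$.
Replace $Z$ by $zZ$ with an independent uniform phase $z$, and fix
$Z$. By polarization it suffices to treat the functions
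$f(z)=\langle\psi,(1-zTZ)^{-1}\psi\rangle$ with $\|\psi\|\le2$. They
have nonnegative real part in the disk, so
$|f|^{1/2}\le\sqrt2\re f^{1/2}$. The mean of $|f|^{1/2}$ on the circle
is therefore at most $\sqrt2f(0)^{1/2}=\sqrt2\|\psi\|$.

In general, let $g$ be a standard complex Gaussian vector. For every
vector $\psi$, the number $\|\psi\|^{1/2}$ is a fixed multiple of
$\E_g|\langle g,\psi\rangle|^{1/2}$. Apply the first case to the row
$g^*F$, and use $\E_g\|g^*F\|^{1/2}\le\|F\|^{1/2}$.
\end{proof}

\end{document}
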